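\documentclass{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb,dsfont}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Notation}[Theorem]{Notation}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newcounter{condition}
\renewcommand{\thecondition}{C\arabic{condition}}
\newenvironment{Condition}{\begin{trivlist}\refstepcounter{condition}\item[ \textbf{Condition}~\textbf{\thecondition.}]\itshape}{\end{trivlist}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathds{R}}
\newcommand{\E}{\mathds{E}}
\newcommand{\Prob}{\mathds{P}}
\newcommand{\1}{\mathds{1}}
\newcommand{\Co}{\mathcal{C}}
\newcommand{\Wa}{\mathcal{W}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\bM}{\mathbf{M}}
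\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\lVert #1 \right\rVert}
\newcommand{\abs}[1]{\left| #1 \right|}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Lip}{Lip}

\title{On H\"ormander's Condition, the Strong Feller Property and Ergodicity for Functional SDEs with Degenerate Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
\textbf{Abstract}. We prove a H\"ormander theorem for the segment process of a stochastic delay equation. The noise may be degenerate. The delays may be incommensurable, and they may enter both the diffusion coefficient and the unforced components of the drift. For such equations the strong Feller property fails generically, already for additive noise, and the classical bracket condition does not even give its asymptotic version. We introduce a bracket condition for the system of all time shifts of the equation. Suppose that it holds on one accessible open set and that a Lyapunov condition is satisfied. Then the semigroup is asymptotically strong Feller, has finitely many ergodic measures, and is exponentially mixing if and only if it is topologically irreducible. For a generic drift, one Brownian motion is enough to satisfy the bracket condition in any dimension.
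\end{abstract}

\section{Introduction}
Fix delays $0=r_0<r_1<\dots<r_n=r$ and let $\Co:=C([-r,0],\R^d)$ carry the supremum norm $\norm{\cdot}$. The subject of this paper is the equation
\begin{align}\label{eq}
\begin{aligned}
\mathrm{d}X(t)&=\big(b(\mathbf X(t))+B(X_t)\big)\dd t+\sigma(\mathbf X(t))\big(\beta(X_t)\dd t+\mathrm{d}W(t)\big),\\
X_0&=x\in\Co,
\end{aligned}
\end{align}
where $X_t(s):=X(t+s)$ for $s\in[-r,0]$ and $\mathbf X(t):=(X(t-r_0),\dots,X(t-r_n))$. The Brownian motion $W$ has dimension $m$, and $\sigma$ is a $d\times m$-matrix with columns $\sigma_1,\dots,\sigma_m$. The functionals $B:\Co\to\R^d$ and $\beta:\Co\to\R^m$ may depend on the whole segment. We do not assume that $\sigma$ has rank $d$.

For non-degenerate noise, the regularity of the Markov process $X_t$ is well understood. If $\sigma$ depends only on the present, the strong Feller property holds after time $r$. Es-Sarhir, von Renesse and Scheutzow \cite{ERS} and Wang and Yuan \cite{WY} derived it from Harnack inequalities. Bachmann \cite{Bachmann} extended it to discontinuous, locally unbounded functional drifts by proving convergence of Girsanov densities, following Maslowski and Seidler \cite{MS}. If $\sigma$ depends on the past, the quadratic variation may reveal the initial segment, as Scheutzow \cite{Scheutzow} observed. Hairer, Mattingly and Scheutzow \cite{HMS} showed that the main consequence of the strong Feller property, uniqueness of the invariant measure, survives. Kulik and Scheutzow \cite{KS} extended this to H\"older coefficients. Both proofs remove a feedback term by Girsanov's theorem and need a right inverse of $\sigma$.

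Much less is known for degenerate noise. Bao, Wang and Yuan \cite{BWY1,BWY2} treat systems of Hamiltonian type whose memory acts on the forced component. Results for more general degeneracies, such as \cite{BM,CE,ORS}, concern the density of the vector $X(t)$, which is not a Markov process. To our knowledge, no bracket condition was known to imply ergodicity of the segment process. We give such a condition.

The proof has two parts. First we show that, on an event of positive probability, a change of the noise can approximately cancel any infinitesimal change of the initial segment. The usual tool, the adjoint equation, would be anticipating here. We replace it by adapted perturbations supported on finitely many short time intervals. Then we couple two solutions by a piecewise constant Cameron--Martin shift and measure their distance by a small power of the norm. This needs neither a stochastic flow on $\Co$ nor bounds for an inverse Malliavin matrix.

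Several ideas come from earlier work. Mixing was deduced from controllability of the linearization for parabolic SPDEs by Hairer and Mattingly \cite{HM1,HM2} and by Kuksin, Nersesyan and Shirikyan \cite{KNS}. Chhaibi and Ekren \cite{CE} treat the time shifts of $W$ as separate rough signals. Our separation of the brackets is a qualitative form of Norris' lemma, see \cite{HP}. Brackets in time-shifted variables occur in deterministic control theory \cite{CMM}. The last step is the weak Harris argument of \cite{HMS}.

\begin{Condition}\label{reg}
The functions $b$ and $\sigma$ are smooth, and $\beta$ is bounded and H\"older continuous of some order $\alpha\in(0,\frac12]$. The functional $B$ is continuously Fr\'echet differentiable, and for each $R$ there is a finite measure $\mu_R$ on $[-r,0]$ with
$$\abs{DB(x)y}\leq\int\abs{y}\dd\mu_R\qquad\text{for }\norm{x}\leq R,\ y\in\Co.$$
The strong solutions $M^x$ of \eqref{eq} with $\beta$ replaced by $0$ do not explode.
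\end{Condition}

\begin{Notation}
The processes $M^x$ are defined on the canonical Wiener space $(\Omega,\mathcal F,\Prob)$ with its augmented filtration. By Girsanov's theorem, \eqref{eq} has a weak solution, unique in law. Its segments form a Markov process with semigroup
$$P_tf(x)=\E\big[Z^x(t)f(M^x_t)\big],\qquad Z^x(t):=\exp\Big(\int_0^t\beta(M^x_s)\cdot\mathrm{d}W(s)-\frac12\int_0^t\abs{\beta(M^x_s)}^2\dd s\Big).$$
We write $P_t^x$ for the transition probabilities.
\end{Notation}

\begin{Condition}\label{lyap}
There is a continuous $\psi:\Co\to[1,\infty)$, bounded on bounded sets and with bounded sublevel sets, and there are $K,c_0>0$ and $\kappa\in[0,1)$ with the following properties. Put $\Psi(x,y):=\psi(x)+\psi(y)$.
\begin{enumerate}
\item $P_t\psi\leq Ke^{-c_0t}\psi+K$ for all $t\geq0$, and $P_t\psi\leq K\psi^{1-\kappa}$ for all large $t$.
\item For each $T$ there are $q,C>0$ with
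$$\E\sup_{t\leq T}\norm{M^x_t-M^y_t}^q\leq C\,\Psi(x,y)^\kappa\norm{x-y}^q\qquad\forall x,y\in\Co.$$
\end{enumerate}
\end{Condition}
For Lipschitz coefficients one takes $\kappa=0$, and \eqref{lyap} reduces to the usual Lyapunov inequality.

\begin{Notation}
Let $\Gamma:=r_1\mathds Z+\dots+r_n\mathds Z$. Its elements are called \emph{sites}. A configuration $\xi=(\xi_\gamma)\in(\R^d)^\Gamma$ stands for the values $(X(t+\gamma))_{\gamma\in\Gamma}$. A \emph{field} is a family $U=(U_\gamma)_{\gamma\in\Gamma}$ of smooth $\R^d$-valued functions, where $U_\gamma$ depends on finitely many variables $\xi_{\gamma'}$ with $\gamma'\leq\gamma$. It is \emph{finite} if all but finitely many $U_\gamma$ vanish identically. The bracket
$$[V,U]:=DU\,V-DV\,U,\qquad (DU\,V)_\gamma:=\sum_{\gamma'}\frac{\partial U_\gamma}{\partial\xi_{\gamma'}}V_{\gamma'},$$
of two fields is a field. Let $\partial_i$ denote the derivative of a coefficient in the argument with delay $r_i$, and put $\sigma_0:=b-\frac12\sum_{k=1}^m(\partial_0\sigma_k)\sigma_k$. For $v\in\R^d$, let $v\delta_\gamma$ be the configuration that equals $v$ at $\gamma$ and $0$ elsewhere. Define
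$$V_{k,\gamma}(\xi):=\sigma_k(\xi_{\gamma-r_0},\dots,\xi_{\gamma-r_n})\,\delta_\gamma\quad(1\leq k\leq m),\qquad V_0(\xi):=\sum_{\gamma\in\Gamma}\sigma_0(\xi_{\gamma-r_0},\dots,\xi_{\gamma-r_n})\,\delta_\gamma.$$
We say that $U$ \emph{commutes with $B$} if
$$\frac{\partial U_\gamma}{\partial\xi_{\gamma'}}(\xi)\,B(x)=0\quad\text{and}\quad DB(x)\big(\phi\,U_\gamma(\xi)\big)=0$$
for all $\gamma,\gamma',\xi,x$ and all $\phi\in C([-r,0],\R)$. This is automatic if $B=0$. Let $\Lie$ be the smallest set which contains every $V_{k,\gamma}$ and which, together with $U$, contains every $[V_{k,\gamma},U]$ and, if $U$ commutes with $B$, also $[V_0,U]$. All fields in $\Lie$ are finite.
\end{Notation}

\begin{Condition}\label{hor}
There are $U^1,\dots,U^N\in\Lie$, a finite set $\Lambda\subset\Gamma$ containing $0$ and all sites on which these fields depend, and an open set $O\subset(\R^d)^\Lambda$ such that the following holds.
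\begin{enumerate}
\item For $\xi\in O$, the span of $U^1(\xi),\dots,U^N(\xi)$ contains $v\delta_0$ for every $v\in\R^d$.
\item For every $x\in\Co$ there is an $s\geq-\min\Lambda$ with $\Prob(M^x\in G_s)>0$. Here $G_s$ is the open set of paths $\omega$ with $(\omega(t+\gamma))_{\gamma\in\Lambda}\in O$ for all $t\in[s,s+r]$.
\end{enumerate}
\end{Condition}
The second requirement is void if $O$ is the whole space. We prove the following four theorems.

\begin{Theorem}[Asymptotic Strong Feller Property]\label{ASF}
Assume \eqref{reg}, \eqref{lyap} and \eqref{hor}. Then there are $C,c,p>0$ such that
$$\abs{P_tf(x)-P_tf(y)}\leq C\,\Psi(x,y)\norm{x-y}^{p}\big(\norm f_\infty+e^{-ct}\Lip f\big)$$
for all $t\geq0$, $x,y\in\Co$ and all bounded Lipschitz functions $f:\Co\to\R$.
\end{Theorem}

\begin{Theorem}[Invariant Measures]\label{finite}
Assume \eqref{reg}, \eqref{lyap} and \eqref{hor}. Then the set of ergodic invariant probability measures is finite and not empty, and their supports are pairwise disjoint.
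\end{Theorem}

\begin{Theorem}[Exponential Mixing]\label{mixing}
Assume \eqref{reg}, \eqref{lyap} and \eqref{hor}. Then the following are equivalent.
\begin{enumerate}
\item[(i)] For all $x,y\in\Co$ there is a $z\in\Co$ such that every open neighbourhood $\mathcal O$ of $z$ satisfies $P^x_t(\mathcal O)P^y_t(\mathcal O)>0$ for some $t$.
\item[(ii)] There is a unique invariant probability measure $\pi$, and for some $C,c>0$
$$\abs{P_tf(x)-\pi(f)}\leq Ce^{-ct}\psi(x)\big(\norm f_\infty+\Lip f\big)$$
for all $t\geq0$, $x\in\Co$ and all bounded Lipschitz functions $f$.
\end{enumerate}
\end{Theorem}

The term $\Lip f$ cannot be removed from these estimates, even for additive noise.

\begin{Theorem}[Failure of the Strong Feller Property]\label{failure}
Assume \eqref{reg} with $n=1$, $B=0$ and constant $\sigma$. Let $v$ belong to the range of $\sigma$, let $w$ be orthogonal to this range, and put
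$$f_j(\zeta,\zeta'):=(v\cdot\nabla_\zeta)^j\,w\cdot b(\zeta,\zeta'),\qquad\zeta,\zeta'\in\R^d.$$
Suppose that, for some $N$, the map $\zeta'\mapsto(f_0,\dots,f_N)(\zeta,\zeta')$ is injective for every $\zeta$. Then $P^x_t$ and $P^y_t$ are mutually singular for all $x\neq y$ and all $t\geq0$.
\end{Theorem}

\begin{Corollary}\label{generic}
Let $n=1$, $B=0$, and let $\sigma$ be constant with $0<\operatorname{rank}\sigma<d$. For all $b$ in a residual subset of $C^\infty(\R^{2d},\R^d)$ with the Whitney topology, the first part of \eqref{hor} holds on the whole space and the injectivity assumption of Theorem \ref{failure} is satisfied.
\end{Corollary}

\begin{Remark}\label{remarks} \
\begin{enumerate}
\item Let $\sigma$ be Lipschitz and let the drift $F$ of $M^x$ satisfy $(F(x)-F(y))\cdot(x(0)-y(0))\leq C\norm{x-y}^2$. Then It\^o's formula and Gronwall's lemma give non-explosion and the second part of \eqref{lyap} with $\kappa=0$.

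\item If there is no delay and $B=0$, the first part of \eqref{hor} is the parabolic H\"ormander condition. It also holds on every open set where $\sigma$ has rank $d$, whatever happens elsewhere.

The noise may also spread through the delays alone. Let $B=0$ and $\sigma=e_1$. Suppose that, for $j\geq2$, the component $b^j$ depends only on the coordinates $j,\dots,d$, at any delays, and on one value of coordinate $j-1$, with nowhere vanishing derivative in that value. After $j-1$ brackets of $V_{1,\gamma}$ with $V_0$, only the first $j$ coordinates are present, and the $j$-th is non-zero at exactly one site. By induction on $j$, \eqref{hor} holds on the whole space.

\item\label{example} Let $g$ be smooth and bounded, with bounded, positive derivative, and consider
\begin{align*}
\mathrm{d}X^1(t)&=-X^1(t)\dd t+\mathrm{d}W(t),\\
\mathrm{d}X^2(t)&=\big(-X^2(t)+g(X^1(t-r))\sin X^1(t)+g(X^2(t-r))\cos X^1(t)\big)\dd t.
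\end{align*}
Condition \eqref{lyap} holds with $\psi=1+\norm{\cdot}$. Condition \eqref{hor} holds by $V_{1,0}$ and the fields \eqref{mixed} below with $j=1,2$. If the noise keeps $X^1$ at $\pi/2$ from time $1$ on, then $X^2(t)\to g(\pi/2)$. The solution depends continuously on the noise, so (i) holds. Thus the equation is exponentially mixing. At the same time Theorem \ref{failure} applies with $N=1$.

\item It is essential that $v\delta_0$ vanishes at all other sites. Let $r=1$, let $g$ be smooth with $g=0$ on $[-2,2]$ and $g(u)=u$ for $\abs u\geq3$, and replace the second equation above by
$$\mathrm{d}X^2(t)=\big(\sin X^1(t)-\sin X^1(t-1)-g(X^2(t))\big)\dd t.$$
Then \eqref{reg} and \eqref{lyap} hold. With the delayed variable frozen, the classical H\"ormander condition holds everywhere. However, $X^2(t)-\int_{t-1}^t\sin X^1(s)\dd s$ stays constant if it starts in $(-1,1)$. By Lemma \ref{tight}, each of these level sets carries an invariant measure. Hence the conclusions of Theorems \ref{ASF} and \ref{finite} both fail.

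\item In contrast to the strong Feller setting, $\beta$ cannot be allowed to be merely bounded and measurable, see Remark \ref{measurable}.

\item Condition \eqref{hor} is not necessary for mixing, as contractive equations without noise show. Also, $b$ and $\sigma$ are smooth and have point delays, so the non-degenerate results of \cite{Bachmann,HMS,KS} are not special cases of ours.
\end{enumerate}
\end{Remark}

\section{A-priori Estimates and Existence}
Conditions \eqref{reg} and \eqref{lyap} are assumed from here to the end of Section \ref{secmix}.

\begin{Notation}
To \emph{truncate at level $\rho$}, take $\chi\in C_c^\infty(\R^d,\R^d)$ with $\chi(v)=v$ for $\abs v\leq\rho+2$, apply $\chi$ to each argument of $b$ and $\sigma$, and replace $B(x)$ by $B(\chi\circ x)$. Then $b$ and $\sigma$ are bounded together with all derivatives, and $B$ is bounded and satisfies \eqref{reg} with a single measure $\mu$. Solutions are unchanged until they leave the ball of radius $\rho+2$.

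For a continuous $\varrho:\Co^2\to[0,1]$, let $\Wa_\varrho(\nu,\nu')$ be the infimum of the integral of $\varrho$ over all couplings of $\nu$ and $\nu'$. For $\varrho(x,y)=1\wedge\norm{x-y}^p$ we write $\Wa_p$.
\end{Notation}

Since $\beta$ is bounded, all moments of $Z^x(t)$ are bounded uniformly in $x$ and $t\leq T$. The second part of \eqref{lyap} with $y=0$ gives
\begin{align}\label{exit}
\lim_{\rho\to\infty}\sup_{\norm x\leq R}\Prob\Big(\sup_{-r\leq t\leq T}\abs{M^x(t)}>\rho\Big)=0.
\end{align}
We shall also use an elementary bound. Let two probability measures be given by finite sums $\nu(f)=\sum_i\E[w_if(Y_i)]$ and $\nu'(f)=\sum_i\E[w_i'f(Y_i')]$ with random weights $w_i,w_i'\geq0$. Pairing $Y_i$ with $Y_i'$ under the weight $w_i\wedge w_i'$, and the remaining mass arbitrarily, gives
\begin{align}\label{couple}
\Wa_p(\nu,\nu')\leq\sum_i\E\big[(w_i\wedge w_i')\norm{Y_i-Y_i'}^p\big]+\sum_i\E\abs{w_i-w_i'}.
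\end{align}

\begin{Lemma}\label{global}
For each $T$ there are $q=q(T)\in(0,\alpha/2]$ and $C$ such that, with $\Delta:=\sup_{s\leq T}\norm{M^x_s-M^y_s}$,
$$\norm{\Delta^q}_{L^2}+\E\abs{Z^x(t)-Z^y(t)}\leq C\,\Psi(x,y)^\kappa\norm{x-y}^q$$
and
\begin{align}\label{rough}
\Wa_p(P^x_t,P^y_t)\leq\big(C\,\Psi(x,y)^\kappa\big)^{p/q}\norm{x-y}^p
\end{align}
for all $x,y\in\Co$, $t\leq T$ and $0<p\leq q$. In particular, $P_t$ is a Feller semigroup.
\end{Lemma}
\begin{proof}
The bound for $\Delta^q$ follows for small $q$ from \eqref{lyap} and Jensen's inequality. Since $\beta$ is bounded and $q\leq\alpha$, we have $\abs{\beta(M^x_s)-\beta(M^y_s)}\leq C\Delta^q$. Hence $\norm{\log Z^x(t)-\log Z^y(t)}_{L^2}\leq C\norm{\Delta^q}_{L^2}$, and the inequality $\abs{e^u-e^v}\leq(e^u+e^v)\abs{u-v}$ gives the bound for the densities. Now \eqref{couple} proves \eqref{rough} for $p=q$. Finally, $\Wa_p\leq\Wa_q^{p/q}$ by Jensen's inequality.
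\end{proof}

\begin{Lemma}\label{tight}
For each $R$, the random variables
$$\Big(M^x_r,\ \frac{M^y_r-M^x_r}{\norm{x-y}}\Big),\qquad\norm x,\norm y\leq R,\ x\neq y,$$
are tight in $\Co^2$, and $\{P^x_t:t\geq r,\norm x\leq R\}$ is tight in $\Co$. Every non-empty closed invariant set carries an invariant probability measure. The invariant probability measures satisfy $\pi(\psi)\leq K$ and form a tight family.
\end{Lemma}
\begin{proof}
For truncated coefficients, both components are It\^o processes on $[0,r]$ with bounded initial values, whose coefficients have uniformly bounded moments of all orders. Kolmogorov's criterion gives tightness, and \eqref{exit} removes the truncation. By the moment bounds for $Z^x$, the measures $P^x_r$ with $\norm x\leq R$ are tight. The same follows for all $t\geq r$, because $P_{t-r}\psi(x)$ is bounded and $\psi$ has bounded sublevel sets. The Krylov--Bogoliubov theorem gives existence.

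If $\pi$ is invariant, then $\pi(\psi\wedge j)\leq\pi\big((Ke^{-c_0t}\psi+K)\wedge j\big)$. Letting $t\to\infty$ and then $j\to\infty$ yields $\pi(\psi)\leq K$. Tightness follows from $\pi=\pi P_r$.
\end{proof}

\section{Brackets and the Linearized Equation}
In this section $x\in\Co$ and $T>r$ are fixed and $M:=M^x$. For an adapted c\`adl\`ag process $y$ on $[-r,T]$, put $\mathcal Ty:=0$ on $[-r,0]$ and
\begin{align*}
\mathcal Ty(t):={}&\int_0^t\Big(\sum_{i=0}^n\partial_ib(\bM(s))y(s-r_i)+DB(M_s)y_s\Big)\dd s\\
&+\sum_{i=0}^n\sum_{k=1}^m\int_0^t\partial_i\sigma_k(\bM(s))y(s-r_i)\dd W^k(s)
\end{align*}
for $t\geq0$. Here $DB$ is extended to bounded Borel functions by continuity in $L^1(\mu_R)$.

\begin{Lemma}\label{linear}
Let $F$ be adapted and c\`adl\`ag on $[-r,T]$ and continuous on $[T-r,T]$. Then $y=F+\mathcal Ty$ has a unique solution. Its final segment $S(F):=y_T\in\Co$ is linear in $F$, and $S(F^j)\to0$ in probability whenever $\norm{F^j}_{L^2[-r,T]}+\norm{F^j_T}\to0$ in probability.
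\end{Lemma}
\begin{proof}
For truncated coefficients, Doob's inequality and Fubini's theorem give
$$\E\sup_{s\leq t}\abs{\mathcal Ty(s)}^2\leq C\,\E\int_{-r}^t\abs{y(s)}^2\dd s.$$
For square integrable $F$, Picard iteration and Gronwall's lemma therefore give a unique solution, and $\E\sup\abs{y-F}^2\leq C\,\E\int_{-r}^T\abs F^2\dd s$. In general, stop when $\abs{M(t)}$ or $\int_{-r}^t\abs F^2\dd s$ reaches a prescribed level.
\end{proof}

\begin{Notation}
The responses to a change $z\in\Co$ of the initial segment, to a bounded deterministic control $h:[0,T]\to\R^m$, and to an impulse $v\in\R^d$ at a time $t\in[0,T-r)$ are
$$Jz:=S\big(z(\cdot\wedge0)\big),\qquad Ah:=S\Big(\int_0^{\cdot\vee0}\sigma(\bM(s))h(s)\dd s\Big),\qquad\Phi(t)v:=S\big(v\1_{[t,T]}\big).$$
By uniqueness, the last formula remains true for $\mathcal F_t$-measurable $v$. By Lemma \ref{linear}, $\Phi$ is continuous in probability.

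Let $\mathcal H$ be the countable set of step functions with rational values and rational jump times. Almost surely, $A$ is linear on $\mathcal H$ over the rationals. So the closure $\Rc$ of $\{Ah:h\in\mathcal H\}$ is a random linear subspace of $\Co$. The distance to it is the random seminorm
$$\abs u_\Rc:=\inf_{h\in\mathcal H}\norm{u+Ah}\leq\norm u.$$
Finally, put $\Xi(t):=(M(t+\gamma))_\gamma$ and, for a finite field $U$,
$$\br U(t):=\sum_\gamma\Phi(t+\gamma)\,U_\gamma(\Xi(t))\in\Co.$$
Only finitely many sites are involved. Thus $\br U(t)$ is defined and continuous in probability for $t\in[L,T-L]$ if $L$ is large. Constants called $L$ never depend on $x$ or $T$.
\end{Notation}

Fix $t$. For an index $a=(k,\gamma)$ with $1\leq k\leq m$, let
$$I_a(s):=W^k(t+\gamma+s)-W^k(t+\gamma).$$
Any finitely many of these processes are independent Brownian motions on a short time interval. Let $I_{aa'}(s):=\int_0^sI_a\circ\mathrm{d}I_{a'}$ be their Stratonovich integrals, so that
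\begin{align}\label{shuffle}
I_aI_{a'}=I_{aa'}+I_{a'a}.
\end{align}
The symbols $O_\Prob$ and $o_\Prob$ refer to bounds in probability as $\eps\downarrow0$.

\begin{Lemma}\label{expansion}
For every finite field $U$ there is an $L$ such that, for $t\in[L,T-L]$,
\begin{align*}
\br U(t+\eps)-\br U(t)={}&\sum_aI_a(\eps)\br{[V_a,U]}(t+\eps)-\sum_{a,a'}I_{aa'}(\eps)\br{[V_{a'},[V_a,U]]}(t+\eps)\\
&+\eps\br{[V_0,U]}(t+\eps)+\mathcal E(\eps).
\end{align*}
The sums are finite and $\mathcal E(\eps)=O_\Prob(\eps)$. If $U$ commutes with $B$, then $\mathcal E(\eps)=o_\Prob(\eps)$.
\end{Lemma}
\begin{proof}
Let $\Lambda_0$ be the set of sites at which $U$ does not vanish identically, and put $\Lambda_{j+1}:=\Lambda_j+\{r_0,\dots,r_n\}$. The bracket $[V_{k,\gamma},U]$ vanishes unless $\gamma\in\Lambda_1$ or $U$ depends on $\xi_\gamma$. Hence the sums are finite. All fields in the statement vanish at the sites outside $\Lambda_2$.

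Only finitely many sites occur below. Choose $L$ so large that the corresponding times $t+\gamma$ lie in $[0,T-2r]$. Let $\eps$ be smaller than $r$ and than the distance between any two of these sites. We write $\mathcal E(\eps)$ for any term with the properties claimed. Moment bounds are understood for truncated coefficients and a likewise truncated $U$. They give bounds in probability for the original objects, which agree with the truncated ones on an event of probability arbitrarily close to one.

\emph{Step 1: moving the impulses from $t$ to $t+\eps$.} For $s\in[0,\eps]$, put $\eta_\gamma(s):=0$ if $\gamma\notin\Lambda_2$. For $\gamma\in\Lambda_2$, let
\begin{align*}
\eta_\gamma(s)={}&U_\gamma(\Xi(t))+\sum_i\int_0^s\partial_ib(\bM(t+\gamma+u))\,\eta_{\gamma-r_i}(u)\dd u\\
&+\sum_{i,k}\int_0^s\partial_i\sigma_k(\bM(t+\gamma+u))\,\eta_{\gamma-r_i}(u)\dd I_{k,\gamma}(u).
\end{align*}
These linear It\^o equations are solved in increasing order of $\gamma$, each in its own filtration $(\mathcal F_{t+\gamma+s})_s$. This is possible because $U_\gamma$ depends only on sites $\gamma'\leq\gamma$. In all moments, uniformly in $s\leq\eps$,
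\begin{align}\label{eta}
\eta_\gamma(s)-\eta_\gamma(0)=O(\eps^{1/2})\ \text{ for all }\gamma,\qquad\eta_\gamma(s)=O(\eps)\ \text{ for }\gamma\notin\Lambda_1.
\end{align}
The second bound follows from the first, since for $\gamma\notin\Lambda_1$ all $\eta_{\gamma-r_i}$ start at $0$.

Define an adapted process $y$ by $y(t+\gamma+s):=\eta_\gamma(s)$ for $\gamma\in\Lambda_2$ and $0\leq s<\eps$, and by $y:=0$ at all other times. The terms of $\mathcal Ty$ that contain $b$ or $\sigma$ vary only on the intervals $t+\gamma+[0,\eps]$ with $\gamma\in\Lambda_3$. For $\gamma\in\Lambda_2$ their increments are those of $\eta_\gamma$. Therefore
$$y-\mathcal Ty=\sum_{\gamma\in\Lambda_2}\Big(\eta_\gamma(0)\1_{[t+\gamma,T]}-\eta_\gamma(\eps)\1_{[t+\gamma+\eps,T]}\Big)-F'-\int_0^{\cdot\vee0}DB(M_u)y_u\dd u,$$
where $F'$ collects the increments for $\gamma\in\Lambda_3\setminus\Lambda_2$. For such $\gamma$, no $\gamma-r_i$ lies in $\Lambda_1$. So $\sup\abs{F'}=O_\Prob(\eps^{3/2})$ by \eqref{eta}.

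By \eqref{reg} and Fubini's theorem, the last integral is bounded by a finite random constant times $\int\abs y\dd u=O_\Prob(\eps)$. If $U$ commutes with $B$, this integral does not change when $\eta_\gamma(s)$ is replaced by $\eta_\gamma(s)-\eta_\gamma(0)$, so it is $O_\Prob(\eps^{3/2})$. Since $S(y-\mathcal Ty)=y_T=0$, Lemma \ref{linear} yields
\begin{align}\label{move}
\br U(t+\eps)-\br U(t)=\sum_{\gamma\in\Lambda_2}\Phi(t+\gamma+\eps)\big(U_\gamma(\Xi(t+\eps))-\eta_\gamma(\eps)\big)+\mathcal E(\eps).
\end{align}

\emph{Step 2: a Taylor formula.} A field $V$ acts on smooth functions $\varphi(\xi,\eta)$ of finitely many variables by
$$\hat V\varphi:=D_\xi\varphi\,V+D_\eta\varphi\,(DV\,\eta).$$
Put $\mathbf B(t):=(B(M_{t+\gamma}))_\gamma$. We claim that
\begin{align}\label{taylor}
\begin{aligned}
\varphi(\Xi(t+\eps),\eta(\eps))={}&\varphi+\sum_aI_a(\eps)\hat V_a\varphi+\sum_{a,a'}I_{aa'}(\eps)\hat V_a\hat V_{a'}\varphi\\
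&+\eps\hat V_0\varphi+\eps D_\xi\varphi\,\mathbf B(t)+o_\Prob(\eps),
\end{aligned}
\end{align}
where the functions on the right are evaluated at $(\Xi(t),\eta(0))$.

If $\varphi$ is a coordinate of $\eta_\gamma$ with $\gamma\notin\Lambda_2$, all terms vanish, since they are linear in the vectors $\eta_{\gamma-r_i-r_j}(0)=0$. Let $\varphi$ be any other coordinate function at a site $\gamma$. By the equations for $M$ and $\eta$ and the definition of $\sigma_0$, its increment is
$$\sum_k\int_0^\eps\hat V_{k,\gamma}\varphi\dd I_{k,\gamma}(s)+\int_0^\eps\Big(\hat V_0\varphi+\frac12\sum_k\hat V_{k,\gamma}^2\varphi+D_\xi\varphi\,\mathbf B(t+s)\Big)\dd s,$$
with integrands evaluated at $(\Xi(t+s),\eta(s))$. In particular, the increment of every coordinate up to time $s\leq\eps$ is $\sum_aI_a(s)\hat V_a\varphi+O(\eps)$ in all moments. Consequently, the integrand $\hat V_{k,\gamma}\varphi$ equals its initial value plus $\sum_aI_a(s)\hat V_a\hat V_{k,\gamma}\varphi$, up to an error $O(\eps)$ in $L^2$. All these terms involve only sites $\gamma'\leq\gamma$, so they are $\mathcal F_{t+\gamma+s}$-measurable. By It\^o's isometry the error contributes $O(\eps^{3/2})$. The term $\frac\eps2\hat V_{k,\gamma}^2\varphi$ turns the iterated It\^o integrals into Stratonovich integrals. This proves \eqref{taylor} for coordinates. The general case follows from the second order Taylor formula and \eqref{shuffle}.

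\emph{Step 3: the brackets.} Apply \eqref{taylor} to the components of $\varphi(\xi,\eta):=U(\xi)-\eta$. For every field $V$ we have $\hat V\varphi=[V,U]+DV\,\varphi$. At the initial point $\varphi=0$, so there
$$\hat V\varphi=[V,U],\qquad\hat V_a\hat V_{a'}\varphi=D[V_{a'},U]\,V_a+DV_{a'}\,[V_a,U].$$
The term $\eps\,DU\,\mathbf B(t)$ is of the type $\mathcal E(\eps)$. We now evaluate the fields at $\Xi(t+\eps)$ instead of $\Xi(t)$. Up to $o_\Prob(\eps)$, this affects only $\sum_aI_a[V_a,U]$. By \eqref{taylor} and \eqref{shuffle}, that sum increases by
$$\sum_{a,a'}I_{aa'}\big(D[V_a,U]\,V_{a'}+D[V_{a'},U]\,V_a\big)+o_\Prob(\eps).$$
After subtracting this correction, the coefficient of $I_{aa'}$ is $-[V_{a'},[V_a,U]]$. Thus
$$U(\Xi(t+\eps))-\eta(\eps)=\Big(\sum_aI_a[V_a,U]-\sum_{a,a'}I_{aa'}[V_{a'},[V_a,U]]+\eps[V_0,U]\Big)(\Xi(t+\eps))+\mathcal E(\eps).$$
Insert this into \eqref{move} and use $\Phi(t+\gamma+\eps)=O_\Prob(1)$.
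\end{proof}

\begin{Lemma}\label{brackets}
For every $U\in\Lie$ there is an $L$ such that $\br U(t)\in\Rc$ almost surely for each $t\in[L,T-L]$.
\end{Lemma}
\begin{proof}
Call a finite field \emph{reachable} if it has this property. For rational $t\in[0,T-r)$ and rational $\eps\downarrow0$, Lemma \ref{linear} gives
$$A\big(\eps^{-1}e_k\1_{[t,t+\eps)}\big)\to\Phi(t)\sigma_k(\bM(t))\quad\text{in probability}.$$
So the limit lies in $\Rc$. By continuity in probability, this extends to every $t\in[0,T-r)$. Hence all $V_{k,\gamma}$ are reachable.

Let $U$ be reachable, and let $t\in[L,T-L]$ with $L$ large. By Lemma \ref{expansion} and continuity in probability,
$$\Big|\sum_a\eps^{-1/2}I_a(\eps)\br{[V_a,U]}(t)\Big|_\Rc\to0$$
in probability, and hence almost surely along some sequence $\eps_j\downarrow0$. The finite-dimensional vectors $(\eps_j^{-1/2}I_a(\eps_j))_a$ are standard Gaussian. So they visit any given open ball infinitely often with positive probability, and then almost surely by Blumenthal's zero-one law. Thus, almost surely, every coordinate vector is a cluster point. It follows that $\abs{\br{[V_a,U]}(t)}_\Rc=0$ for each $a$.

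Hence all $[V_a,U]$ are reachable, and so are all $[V_{a'},[V_a,U]]$. If $U$ commutes with $B$, then Lemma \ref{expansion} with a larger $L$ reduces to
$$\eps\abs{\br{[V_0,U]}(t+\eps)}_\Rc=o_\Prob(\eps).$$
Therefore $[V_0,U]$ is reachable.
\end{proof}

\begin{Proposition}\label{null}
Assume \eqref{hor}. There is an $L$ with $\Lambda\subset[-L,L]$ such that, for all $z\in\Co$ and $s\in[L,T-L-r]$,
$$Jz\in\Rc\quad\text{almost surely on }\{M\in G_s\}.$$
\end{Proposition}
\begin{proof}
Choose such an $L>r$ for which Lemma \ref{brackets} applies to $U^1,\dots,U^N$. Fix $t\in[s,s+r]$. On $\{M\in G_s\}$, each $v\delta_0$ is a linear combination of the $U^j(\Xi(t))$, and $\Phi(t)v$ is the same combination of the $\br{U^j}(t)$. So the range of $\Phi(t)$ lies in $\Rc$, almost surely on this event.

Let $y$ solve $y=z(\cdot\wedge0)+\mathcal Ty$, and put
$$\tilde y:=y\1_{[-r,s)},\qquad F:=z(\cdot\wedge0)+\mathcal T\tilde y-\tilde y.$$
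Then $S(F)=Jz-\tilde y_T=Jz$. The process $F$ is adapted, vanishes before $s$, is continuous on $[s,T]$ and is constant after $s+r$. Take a partition $s=t_0<\dots<t_l=s+r$, and freeze $F$ at the left endpoint of each subinterval. The resulting adapted step processes converge uniformly to $F$ as the mesh tends to zero. By Lemma \ref{linear},
$$Jz=\lim\Big(\Phi(s)F(s)+\sum_{j=1}^l\Phi(t_j)\big(F(t_j)-F(t_{j-1})\big)\Big)$$
in probability. On $\{M\in G_s\}$, each of these sums lies in the closed space $\Rc$.
\end{proof}

\section{Asymptotic Strong Feller Property}
The next lemma shows that only the distance of $Jz$ from $\Rc$ matters for the transport cost. It does not use \eqref{hor}.

\begin{Lemma}\label{infinitesimal}
Let $T>r$ and $0<p<q(T)$. If $x_j\to x$ and $z_j\to z$ in $\Co$, and if $\eps_j\downarrow0$, then
$$\limsup_{j\to\infty}\eps_j^{-p}\,\Wa_p\big(P_T^{x_j},P_T^{x_j+\eps_jz_j}\big)\leq\E\big[Z^x(T)\abs{Jz}_\Rc^p\big],$$
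where $J$ and $\Rc$ are formed along $M^x$.
\end{Lemma}
\begin{proof}
Write $y_j:=x_j+\eps_jz_j$ and $Z^x:=Z^x(T)$. Fix $\rho,\vartheta>0$. For a path $\omega$, put
$$\phi(\omega):=1\wedge\Big(\rho+1-\sup_{[-r,T]}\abs\omega\Big)^+.$$
Expressions containing the factor $\phi(M^x)$ are unchanged by truncation at level $\rho$. In particular, $\phi(M^x)Z^x\norm{Jz+Ah}^p$ is integrable for each $h\in\mathcal H$. By dominated convergence, there are $h_1,\dots,h_l\in\mathcal H$ and a measurable partition $E_1,\dots,E_l$ of $\Omega$ with
\begin{align}\label{partition}
\sum_{i=1}^l\E\big[\1_{E_i}\phi(M^x)Z^x\norm{Jz+Ah_i}^p\big]<\E\big[Z^x\abs{Jz}_\Rc^p\big]+\vartheta.
\end{align}
By approximation, we may take the $E_i$ from the algebra generated by the sets $\{W^k(t)\leq u\}$ with $0<t\leq T$ and $u\in\R$.

Consider the shifts and densities
$$\Theta_{ij}\omega:=\omega+\eps_j\int_0^{\cdot\wedge T}h_i\dd s,\qquad H_{ij}:=\exp\Big(-\eps_j\int_0^Th_i\cdot\mathrm{d}W-\frac{\eps_j^2}2\int_0^T\abs{h_i}^2\dd s\Big).$$
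The Cameron--Martin formula says $\E Y=\E[(Y\circ\Theta_{ij})H_{ij}]$. The process $N^{ij}:=M^{y_j}\circ\Theta_{ij}$ solves the equation for $M^{y_j}$ with the additional drift $\eps_j\sigma h_i$. Put $N^{0j}:=M^{y_j}$ and
\begin{align*}
w_{0j}&:=(1-\phi(M^{x_j}))Z^{x_j},&w_{0j}'&:=(1-\phi(M^{y_j}))Z^{y_j},\\
w_{ij}&:=\1_{E_i}\phi(M^{x_j})Z^{x_j},&w_{ij}'&:=\big(\big(\1_{E_i}\phi(M^{y_j})Z^{y_j}\big)\circ\Theta_{ij}\big)H_{ij},\qquad i\geq1.
\end{align*}
Then
$$P_Tf(x_j)=\sum_{i=0}^l\E\big[w_{ij}f(M^{x_j}_T)\big],\qquad P_Tf(y_j)=\sum_{i=0}^l\E\big[w_{ij}'f(N^{ij}_T)\big],$$
and we estimate the terms in \eqref{couple}.

For $i=0$, Lemma \ref{global} gives
$$\E|w_{0j}-w_{0j}'|=O(\eps_j^q),\qquad\eps_j^{-p}\,\E\big[w_{0j}\|M^{x_j}_T-M^{y_j}_T\|^p\big]\leq C\norm{w_{0j}}_{L^2},$$
with $C$ independent of $\rho$ and $j$. By \eqref{exit}, the last bound tends to zero as $\rho\to\infty$, uniformly in $j$.

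For $i\geq1$, the weight $w_{ij}$ vanishes unless $M^{x_j}$ stays in the ball of radius $\rho+1$. The same holds for $w_{ij}'$ and $N^{ij}$. So both terms in \eqref{couple} can be computed with truncated coefficients. We compare the weights factor by factor. Each $W^k(t)$ has a bounded density, so $\1_{E_i}\circ\Theta_{ij}\neq\1_{E_i}$ has probability $O(\eps_j)$. By Lemma \ref{derivative}, $\phi(N^{ij})-\phi(M^{x_j})=O(\eps_j)$ in all moments. Likewise $H_{ij}-1=O(\eps_j)$. Moreover,
$$\log Z^{y_j}\circ\Theta_{ij}=\int_0^T\beta(N^{ij}_s)\cdot(\mathrm{d}W(s)+\eps_jh_i\dd s)-\frac12\int_0^T|\beta(N^{ij}_s)|^2\dd s,$$
so $Z^{y_j}\circ\Theta_{ij}-Z^{x_j}=O(\eps_j^\alpha)$ in all moments, as in the proof of Lemma \ref{global}. Since $\alpha\leq\frac12$, H\"older's inequality yields
$$\E|w_{ij}-w_{ij}'|=O(\eps_j^\alpha).$$
Finally, Lemma \ref{derivative} gives
$$\limsup_{j\to\infty}\eps_j^{-p}\,\E\big[(w_{ij}\wedge w_{ij}')\|N^{ij}_T-M^{x_j}_T\|^p\big]\leq\E\big[\1_{E_i}\phi(M^x)Z^x\norm{Jz+Ah_i}^p\big].$$
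As $p<q<\alpha$, the differences of the weights are $o(\eps_j^p)$. Sum over $i$, use \eqref{partition}, and let $\vartheta\to0$ and $\rho\to\infty$.
\end{proof}

\begin{Proposition}\label{local}
Assume \eqref{hor}. For all $R,T_0>0$ there are $T_1\geq T_0$ and $\theta_1<1$ with the following property. For every sufficiently small $p>0$ there is an $\eps_0\in(0,1]$ such that
$$\Wa_p(P^x_{T_1},P^y_{T_1})\leq\theta_1\norm{x-y}^p\qquad\text{if }\norm x\leq R\text{ and }\norm{x-y}\leq\eps_0.$$
\end{Proposition}
\begin{proof}
Let $\norm x\leq R$ and $0<\eps:=\norm{x-y}\leq1$. Put
$$x':=M^x_r,\qquad y':=M^y_r,\qquad z':=\frac{y'-x'}\eps,\qquad\mathrm{d}Q:=\big(Z^x(r)\wedge Z^y(r)\big)\dd\Prob.$$
By Lemmas \ref{global} and \ref{tight}, there is a compact set $\mathcal K\subset\Co^2$, depending only on $R$, such that $Q((x',z')\in\mathcal K)\geq\frac12$ for small $\eps$.

\emph{Choice of the time.} Take $L$ from Proposition \ref{null}. Let $G^T$ be the union of the sets $G_s$ over all rational $s\in[L,T-L-r]$. The function
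$$a(u,T):=\E\big[Z^u(T)\1_{G^T}(M^u)\big]$$
is non-decreasing in $T$. It is lower semicontinuous in $u\in\Co$, by Fatou's lemma and because $G^T$ is open. A path in $G_s$ also lies in $G_{s'}$ for all $s'$ close to $s$. Hence \eqref{hor} and the Markov property at time $L$ show that, for each $u$, $a(u,T)>0$ for large $T$. By compactness, there are $T>T_0\vee r$ and $a_0>0$ with $a(u,T)\geq a_0$ for all $(u,z)\in\mathcal K$.

Fix this $T$, let $q:=q(T)$ and $0<p\leq q/2$. The constants $C$ below do not depend on $p$. We use twice that
\begin{align}\label{bernoulli}
s^\lambda\leq1+\lambda s\qquad\text{for }s\geq0,\ 0<\lambda\leq1.
\end{align}

\emph{Estimate on $\mathcal K$.} Let $(u,z)\in\mathcal K$ and linearize along $M^u$. By Lemma \ref{derivative} and \eqref{exit}, $Jz$ is the limit in probability of difference quotients. So Lemma \ref{global} and Fatou's lemma give $\E[Z^u(T)\norm{Jz}^q]\leq C$. By Proposition \ref{null} and \eqref{bernoulli},
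$$\E\big[Z^u(T)\abs{Jz}_\Rc^p\big]\leq\E\big[Z^u(T)\norm{Jz}^p\1_{M^u\notin G^T}\big]\leq1-a_0+Cp.$$
Since $\mathcal K$ is compact, Lemma \ref{infinitesimal} implies
\begin{align}\label{onK}
\limsup_{\eps\downarrow0}\sup_{(u,z)\in\mathcal K}\eps^{-p}\,\Wa_p(P^u_T,P^{u+\eps z}_T)\leq1-a_0+Cp.
\end{align}

\emph{Estimate outside $\mathcal K$.} By \eqref{rough} and \eqref{bernoulli},
\begin{align}\label{offK}
\eps^{-p}\,\Wa_p(P^{x'}_T,P^{y'}_T)\leq1+\frac{2p}q\big(C\,\Psi(x',y')\norm{z'}^q\big)^{1/2}.
\end{align}
We have $\int\Psi(x',y')\dd Q\leq P_r\psi(x)+P_r\psi(y)\leq C$, and $\int\norm{z'}^q\dd Q\leq C$ by Lemma \ref{global}. So the last term in \eqref{offK} has $Q$-integral at most $Cp$.

\emph{Conclusion.} The image of $Q$ under $(x',y')$ can be completed to a coupling of $P^x_r$ and $P^y_r$ by adding mass at most $C\eps^q$. By \eqref{convex}, \eqref{onK} and \eqref{offK},
$$\eps^{-p}\,\Wa_p(P^x_{r+T},P^y_{r+T})\leq\int\eps^{-p}\,\Wa_p(P^{x'}_T,P^{y'}_T)\dd Q+C\eps^{q-p}\leq1-\frac{a_0}2+Cp+o(1)$$
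as $\eps\downarrow0$, uniformly in $x$ and $y$. Take $T_1:=r+T$, $\theta_1:=1-a_0/4$ and $Cp\leq a_0/8$.
\end{proof}

It is important that $\theta_1$ does not depend on $p$. This allows us to make the expansion outside a bounded set as small as we like.

\begin{Proposition}\label{contract}
Assume \eqref{hor}. There are $T\geq r$ with $Ke^{-c_0T}\leq\frac14$, constants $C,p>0$ and $\theta<1$, and a continuous $\varrho:\Co^2\to[0,1]$ such that $\varrho(x,y)\geq1\wedge\norm{x-y}$,
\begin{align}
\Wa_\varrho(P^x_s,P^y_s)&\leq C\,\Psi(x,y)\norm{x-y}^{p/2}&&\text{for }0\leq s\leq T,\label{short}\\
\Wa_\varrho(P^x_T,P^y_T)&\leq\theta\varrho(x,y)&&\text{if }\varrho(x,y)<1.\label{contr}
\end{align}
\end{Proposition}
\begin{proof}
For $\lambda>0$, put $w:=1+\lambda\Psi$ and $w_t(x,y):=1+\lambda P_t\psi(x)+\lambda P_t\psi(y)$. Whenever $Ke^{-c_0t}\leq\frac14$, condition \eqref{lyap} gives
\begin{align}\label{weights}
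\frac{w_t}w\leq1+2\lambda K\ \text{ everywhere},\qquad\frac{w_t}w\leq\theta_\lambda:=\frac{1+4\lambda K}{1+8\lambda K}\ \text{ on }\{\Psi>8K\}.
\end{align}
Choose $T_0\geq r$ so large that this inequality for $t$ and $P_t\psi\leq K\psi^{1-\kappa}$ hold for all $t\geq T_0$. The latter implies $w_t/w\leq C_\lambda\Psi^{-\kappa}$. Let $R$ bound the set $\{\psi\leq8K\}$, and take $T:=T_1$ and $\theta_1$ from Proposition \ref{local}.

Next fix $\lambda$ with $\theta_1(1+2\lambda K)<1$. With $C$ and $q=q(T)$ from \eqref{rough}, fix $p\leq q$ so small that Proposition \ref{local} applies and
$$(CC_\lambda)^{p/q}\,\theta_\lambda^{1-p/q}<1.$$
Let $\eps_0$ be the corresponding radius. Then there is a $\theta<1$ with
\begin{align}\label{product}
\Wa_p(P^x_T,P^y_T)\,w_T(x,y)\leq\theta^2\norm{x-y}^pw(x,y)\qquad\text{if }\norm{x-y}\leq\eps_0.
\end{align}
For $\Psi\leq8K$, this follows from Proposition \ref{local} and \eqref{weights}. For $\Psi>8K$, it follows from \eqref{rough} and $w_T/w\leq\theta_\lambda^{1-p/q}(C_\lambda\Psi^{-\kappa})^{p/q}$. Define
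$$\varrho(x,y):=1\wedge\big(\eps_0^{-p}\norm{x-y}^pw(x,y)\big)^{1/2}.$$
Then $1\wedge\norm{x-y}\leq\varrho(x,y)$ and $\varrho(x,y)^2\leq\eps_0^{-p}(1\wedge\norm{x-y}^p)w(x,y)$. The Cauchy--Schwarz inequality gives
$$\Wa_\varrho(P^x_s,P^y_s)^2\leq\eps_0^{-p}\,\Wa_p(P^x_s,P^y_s)\,w_s(x,y).$$
Now \eqref{rough} and \eqref{lyap} imply \eqref{short}. If $\varrho(x,y)<1$, then $\norm{x-y}<\eps_0$, and \eqref{product} implies \eqref{contr}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ASF}]
By Lemma \ref{transport}, there is a Markov chain $(Y_k,Y_k')$ on $\Co^2$ whose transition from $(x,y)$ is a $\varrho$-optimal coupling of $P^x_T$ and $P^y_T$. Put $\varrho_k:=\varrho(Y_k,Y_k')$ and $\tau:=\inf\{k:\varrho_k=1\}$. By \eqref{contr} and $\varrho\leq1$, the sequence $\varrho_k$ is a supermartingale. Optional stopping and an induction using \eqref{contr} give
\begin{align}\label{chain}
\Prob(\tau<\infty)\leq\E\varrho_0,\qquad\E[\varrho_k\1_{\tau\geq k}]\leq\theta^k\,\E\varrho_0.
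\end{align}
On $\{\tau=\infty\}$ we have $\norm{Y_k-Y_k'}\leq\varrho_k$. Starting the chain at $(x,y)$, we obtain
$$\abs{P_{kT}f(x)-P_{kT}f(y)}\leq\big(2\norm f_\infty+\theta^k\Lip f\big)\varrho(x,y).$$
For $t=s+kT$ with $0\leq s<T$, integrate this against an optimal coupling of $P^x_s$ and $P^y_s$ and use \eqref{short}. This proves the theorem with exponent $p/2$.
\end{proof}

\section{Invariant Measures and Mixing}\label{secmix}
We keep $T$, $\theta$, $\varrho$ and the chain $(Y_k,Y_k')$ from the previous section.

\begin{proof}[Proof of Theorem \ref{finite}]
Existence follows from Lemma \ref{tight} and the ergodic decomposition. Let $\pi\neq\pi'$ be ergodic, and hence mutually singular. We claim that $\varrho=1$ on $\operatorname{supp}\pi\times\operatorname{supp}\pi'$.

Otherwise, start the chain with law $\pi\otimes\pi'$. Then $a:=1-\E\varrho_0>0$. By \eqref{chain}, $\norm{Y_k-Y_k'}\to0$ with probability at least $a$. Choose disjoint compact sets $\mathcal K,\mathcal K'$ with $\pi(\mathcal K)\wedge\pi'(\mathcal K')>1-a/3$. Since $Y_k$ and $Y_k'$ have the laws $\pi$ and $\pi'$,
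$$\Prob\big(\norm{Y_k-Y_k'}\geq\operatorname{dist}(\mathcal K,\mathcal K')\big)\geq1-2a/3$$
for every $k$. This contradiction proves the claim.

Since $\varrho$ vanishes on the diagonal, the supports are disjoint. By Lemma \ref{tight}, there is one compact set that meets all supports. On this set, $\varrho<1$ for all sufficiently close pairs of points. Hence there are only finitely many supports.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mixing}]
If (ii) holds, any $z\in\operatorname{supp}\pi$ satisfies (i). Conversely, assume (i), and put
$$g_k(x,y):=\Wa_\varrho(P^x_{kT},P^y_{kT}).$$
By Lemma \ref{transport} and \eqref{contr}, $g_k$ is continuous and non-increasing in $k$.

Given $x$ and $y$, take $z$ from (i). By \eqref{short}, $z$ has an open neighbourhood $\mathcal O$ with $\Wa_\varrho(P^u_s,P^{u'}_s)\leq\frac12$ for all $u,u'\in\mathcal O$ and $s\leq T$. Take the corresponding time $t$, and write $t+s=kT$ with $0\leq s<T$. Applying \eqref{convex} to $P^x_t\otimes P^y_t$ gives $g_k(x,y)<1$. So the increasing open sets $\{g_k<1\}$ cover $\Co^2$.

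By Lemma \ref{tight}, there is a compact $\mathcal K$ with $P^x_T(\mathcal K)\geq\frac12$ whenever $\psi(x)\leq8K$. Choose $k\geq1$ with $\max_{\mathcal K^2}g_{k-1}<1$. Using the product coupling in the first step, we find
$$g_k\leq\theta':=1-\tfrac14\big(1-\max_{\mathcal K^2}g_{k-1}\big)<1\qquad\text{on }\{\Psi\leq8K\}.$$
Together with \eqref{contr}, this gives $g_k\leq(\theta\vee\theta')\varrho$ on $\{\Psi\leq8K\}$. Moreover, $g_k\leq\varrho$ everywhere.

Choose $\lambda'>0$ with $(\theta\vee\theta')(1+2\lambda'K)<1$, and put $\tilde\varrho:=\big(\varrho\,(1+\lambda'\Psi)\big)^{1/2}$. By the Cauchy--Schwarz inequality and \eqref{weights} for $\lambda'$, the $\varrho$-optimal coupling of $P^x_{kT}$ and $P^y_{kT}$ has $\tilde\varrho$-cost at most $\tilde\theta\tilde\varrho(x,y)$, with one constant $\tilde\theta<1$ for all $x,y$. Let $\pi$ be invariant, and iterate this coupling from $\delta_x\otimes\pi$. Since $\tilde\varrho(x,y)\geq1\wedge\norm{x-y}$ and $\pi(\psi)\leq K$,
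$$\abs{P_{jkT}f(x)-\pi(f)}\leq C\tilde\theta^j\psi(x)\big(\norm f_\infty+\Lip f\big).$$
For the remaining times, integrate against $P^x_s$ and use $P_s\psi\leq2K\psi$. The convergence implies that $\pi$ is unique.
\end{proof}

\section{Failure of the Strong Feller Property}
As in \cite{Scheutzow,HMS}, we reconstruct the past from quadratic covariations. Here they are taken of the drift of an unforced component, which can be read off from the path.

\begin{proof}[Proof of Theorem \ref{failure}]
The measure $P^x_t$ is equivalent to the law of $M^x_t$, so we may assume $\beta=0$. Let $M$ be $M^x$ or $M^y$, and let $I\subset[0,\infty)$ be a compact interval of length in $(0,r]$. We show that $M|_{I-r}$ is almost surely a Borel function of $M|_I$, with the same function for both initial values.

The process $w\cdot M$ is continuously differentiable on $I$ with derivative $f_0(\bM)$. Thus $M|_I$ determines $f_0(\bM)$ on $I$. Suppose that $f_j(\bM)$ has been determined on $I$. Choose $v'$ with $\sigma\sigma^\top v'=v$. For a partition $(s_i)$ of $[s,s']\subset I$, consider
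$$\sum_i\big(f_j(\bM(s_{i+1}))-f_j(\bM(s_i))\big)\;v'\cdot\big(M(s_{i+1})-M(s_i)\big).$$
Split the increment of $f_j$ by changing the delayed argument first. The first part,
$$f_j(M(s_i),M(s_{i+1}-r))-f_j(M(s_i),M(s_i-r)),$$
is $\mathcal F_{s_i}$-measurable and tends to zero uniformly with the mesh. Its contribution is the stochastic integral of a uniformly small predictable process, so it tends to zero in probability. The second part equals
$$\big(\nabla_\zeta f_j(\bM(s_i))+o(1)\big)\cdot\big(M(s_{i+1})-M(s_i)\big),$$
uniformly in $i$. Hence the sums converge in probability to
$$\int_s^{s'}\nabla_\zeta f_j(\bM(u))\cdot\sigma\sigma^\top v'\dd u=\int_s^{s'}f_{j+1}(\bM(u))\dd u.$$
Along a subsequence, the convergence is almost sure for both initial values and all rational $s,s'$. This determines the continuous function $f_{j+1}(\bM)$ on $I$.

The map $(\zeta,\zeta')\mapsto(\zeta,f_0,\dots,f_N)$ is continuous and injective, so it has a Borel inverse on its range. Thus $M|_I$ determines $M|_{I-r}$. Start from $[t-r,t]\cap[0,\infty)$ and repeat this finitely often. We obtain one Borel map which sends $M^x_t$ to $x$ and $M^y_t$ to $y$ almost surely.
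\end{proof}

\begin{proof}[Proof of Corollary \ref{generic}]
Let $v=\sigma_k$ be a non-zero column. The field $[V_0,V_{k,0}]$ has the component $-(v\cdot\nabla_\zeta)b(\xi_0,\xi_{-r})$ at site $0$ and the component $-(v\cdot\nabla_{\zeta'})b(\xi_r,\xi_0)$ at site $r$. A bracket with $V_{k,\gamma}$ differentiates with respect to $\xi_\gamma$ in the direction $v$. For $\gamma=-r$, this removes the second component. Hence
\begin{align}\label{mixed}
-(v\cdot\nabla_\zeta)^j(v\cdot\nabla_{\zeta'})b(\xi_0,\xi_{-r})\,\delta_0\in\Lie,\qquad j\geq1.
\end{align}
The $d\times3d$-matrices of rank less than $d$ form finitely many manifolds of codimension at least $2d+1$. By Theorem \ref{thom} with $l=1$, for generic $b$ the vectors \eqref{mixed} with $j\leq3d$ span $\R^d\delta_0$ at every point of $\R^{2d}$.

Let $w\neq0$ be orthogonal to the range of $\sigma$. Injectivity with $N=3d$ fails exactly if two distinct points of $\R^{2d}$ have the same first component and the same values of $f_0,\dots,f_{3d}$. This condition has codimension $4d+1$, so Theorem \ref{thom} applies with $l=2$.
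\end{proof}

\begin{Remark}\label{measurable}
Add the constant drifts $\beta=\pm1$ to the equation in item \ref{example} of Remark \ref{remarks}, and let $\pi_\pm$ be invariant measures of the two equations. The proof of Theorem \ref{failure} applies to the two stationary solutions on $\R$ and recovers their whole past from one segment. The time average of $X^1$ over the past is $\pm1$. Hence there is a Borel set $E\subset\Co$ with $\pi_+(E)=1$ and $\pi_-(E)=0$. Both stationary processes solve \eqref{eq} with $\beta:=2\1_E-1$. This equation has two invariant measures, although it satisfies (i) and all assumptions of Theorem \ref{mixing} except the continuity of $\beta$.
\end{Remark}

\appendix
\section{Appendix}
\begin{Lemma}\label{derivative}
Let the coefficients be truncated and let $h$ be bounded and deterministic. Let $x_j\to x$ and $z_j\to z$ in $\Co$, and let $\eps_j\downarrow0$. Let $N^j$ solve the equation for $M^{x_j+\eps_jz_j}$ with the additional drift $\eps_j\sigma h$. Then $Y^j:=(N^j-M^{x_j})/\eps_j$ satisfies
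$$\sup_j\E\sup_{[-r,T]}\abs{Y^j}^l<\infty\quad\forall l\geq1,\qquad\E\norm{Y^j_T-Jz-Ah}^2\to0.$$
\end{Lemma}
\begin{proof}
The moment bound and the convergence of $M^{x_j}$ and $N^j$ to $M^x$ follow from the Burkholder--Davis--Gundy inequality and Gronwall's lemma. Let $y$ solve
$$y=z(\cdot\wedge0)+\int_0^{\cdot\vee0}\sigma(\bM^x)h\dd s+\mathcal Ty.$$
Then $Y^j$ solves the same equation with $z_j$ for $z$, with $\sigma$ evaluated along $N^j$, and with each derivative in $\mathcal T$ averaged over the line from $M^{x_j}$ to $N^j$. These averages are bounded. At each time they converge in probability, in operator norm, to the derivatives along $M^x$. Subtract the two equations, and apply dominated convergence and Gronwall's lemma.
\end{proof}

\begin{Lemma}\label{transport}
Let $\varrho:\Co^2\to[0,1]$ be continuous. Then $\Wa_\varrho$ is continuous under weak convergence, and optimal couplings exist and can be chosen measurably in the marginals. Consequently, for every coupling $\Pi$ of $\nu$ and $\nu'$,
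\begin{align}\label{convex}
\Wa_\varrho(\nu P_t,\nu'P_t)\leq\int\Wa_\varrho(P^x_t,P^y_t)\,\Pi(\mathrm{d}x,\mathrm{d}y).
\end{align}
\end{Lemma}
\begin{proof}
See Theorems 4.1 and 5.20 and Corollary 5.22 in \cite{Villani}. For \eqref{convex}, integrate the optimal couplings against $\Pi$.
\end{proof}

\begin{Theorem}\label{thom}
Let $\Sigma$ be a submanifold of the space of $l$-tuples of $k$-jets of maps $\R^N\to\R^d$ at $l$ distinct points, with codimension greater than $lN$. Then the smooth maps whose $l$-tuples of jets never lie in $\Sigma$ form a residual set in the Whitney topology.
\end{Theorem}
\begin{proof}
This is a special case of the multijet transversality theorem, see Theorems 4.9 and 4.13 in Chapter II of \cite{GG}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bachmann} S.~Bachmann.
\newblock On the strong Feller property and well-posedness for SDEs with functional, locally unbounded drift.
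\newblock arXiv preprint, August 2018.

\bibitem{BWY1} J.~Bao, F.-Y. Wang, and C.~Yuan.
\newblock Derivative formula and Harnack inequality for degenerate functional SDEs.
\newblock {\em Stoch. Dyn.}, 13, 2013.

\bibitem{BWY2} J.~Bao, F.-Y. Wang, and C.~Yuan.
\newblock Asymptotic log-Harnack inequality and applications for stochastic systems of infinite memory.
\newblock {\em Stochastic Process. Appl.}, 129:4576--4596, 2019.

\bibitem{BM} D.~R. Bell and S.-E.~A. Mohammed.
\newblock Smooth densities for degenerate stochastic delay equations with hereditary drift.
\newblock {\em Ann. Probab.}, 23:1875--1894, 1995.

\bibitem{CMM} C.~Califano, L.~A. M\'arquez-Mart\'inez, and C.~H. Moog.
\newblock Extended Lie brackets for nonlinear time-delay systems.
\newblock {\em IEEE Trans. Automat. Control}, 56:2213--2218, 2011.

\bibitem{CE} R.~Chhaibi and I.~Ekren.
\newblock The H\"ormander condition for delayed stochastic differential equations.
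\newblock {\em Ann. H. Lebesgue}, 3:1023--1048, 2020.

\bibitem{ERS} A.~Es-Sarhir, M.-K. von Renesse, and M.~Scheutzow.
\newblock Harnack inequality for functional SDEs with bounded memory.
\newblock {\em Electron. Commun. Probab.}, 14:560--565, 2009.

\bibitem{GG} M.~Golubitsky and V.~Guillemin.
\newblock {\em Stable Mappings and Their Singularities}.
\newblock Springer, 1973.

\bibitem{HM1} M.~Hairer and J.~C. Mattingly.
\newblock Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing.
\newblock {\em Ann. of Math.}, 164:993--1032, 2006.

\bibitem{HM2} M.~Hairer and J.~C. Mattingly.
\newblock A theory of hypoellipticity and unique ergodicity for semilinear stochastic PDEs.
\newblock {\em Electron. J. Probab.}, 16:658--738, 2011.

\bibitem{HMS} M.~Hairer, J.~C. Mattingly, and M.~Scheutzow.
\newblock Asymptotic coupling and a general form of Harris' theorem with applications to stochastic delay equations.
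\newblock {\em Probab. Theory Related Fields}, 149:223--259, 2011.

\bibitem{HP} M.~Hairer and N.~S. Pillai.
\newblock Regularity of laws and ergodicity of hypoelliptic SDEs driven by rough paths.
\newblock {\em Ann. Probab.}, 41:2544--2598, 2013.

\bibitem{KNS} S.~Kuksin, V.~Nersesyan, and A.~Shirikyan.
\newblock Exponential mixing for a class of dissipative PDEs with bounded degenerate noise.
\newblock {\em Geom. Funct. Anal.}, 30:126--187, 2020.

\bibitem{KS} A.~Kulik and M.~Scheutzow.
\newblock Well-posedness, stability and sensitivities for stochastic delay equations: a generalized coupling approach.
\newblock {\em Ann. Probab.}, 48:3041--3076, 2020. arXiv:1808.06050.

\bibitem{MS} B.~Maslowski and J.~Seidler.
\newblock Probabilistic approach to the strong Feller property.
\newblock {\em Probab. Theory Related Fields}, 118:187--210, 2000.

\bibitem{ORS} A.~Ohashi, F.~Russo, and E.~Shamarova.
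\newblock Smoothness of densities for path-dependent SDEs under H\"ormander's condition.
\newblock {\em J. Funct. Anal.}, 281, 2021.

\bibitem{Scheutzow} M.~Scheutzow.
\newblock Exponential growth rates for stochastic delay differential equations.
\newblock {\em Stoch. Dyn.}, 5:163--174, 2005.

\bibitem{Villani} C.~Villani.
\newblock {\em Optimal Transport: Old and New}.
\newblock Springer, 2009.

\bibitem{WY} F.-Y. Wang and C.~Yuan.
\newblock Harnack inequalities for functional SDEs with multiplicative noise and applications.
\newblock {\em Stochastic Process. Appl.}, 121:2692--2710, 2011.

\end{thebibliography}
\end{document}
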